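\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\def\co{\colon\thinspace}
\newcommand{\p}{\partial}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\zn}{\Z_n}
\newcommand{\DT}{{\bf T}}
\newcommand{\DD}{\mathcal D}
\newcommand{\ssw}{\mathcal{SW}}
\newcommand{\wtN}{\widetilde N}
\newcommand{\wtX}{\widetilde X}
\newcommand{\sts}{S^2\times S^2}
\renewcommand{\theenumi}{\roman{enumi}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title[Torus surgery and homologically trivial actions]
{Torus surgery and homologically trivial actions on spin $4$--manifolds}
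\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Starting from $\Z_2\oplus\zn$ actions whose singular set is a configuration of
surfaces, we construct homologically trivial symplectic actions of every cyclic
group of odd order on homotopy $K3$ surfaces. A torus surgery argument then
shows that $K3\,\#\,(\sts)$ has periodic diffeomorphisms of every odd order,
although it has no smooth circle action. This answers a question of W.~Chen.
\end{abstract}

\maketitle

\section{Introduction}
A group action is {\em homologically trivial} if every element induces the
identity on integral homology. The simplest examples are finite subgroups of
circle actions. By a theorem of Atiyah and Hirzebruch~\cite{AH}, a closed spin
$4$--manifold with nonzero signature has no nontrivial smooth circle action.
Two questions ask how much of this rigidity remains for finite groups.
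Edmonds~\cite[Problem 4.124]{kirby} asked whether the $K3$ surface has a
nontrivial periodic diffeomorphism that is homologically trivial.
Chen~\cite{chen:orders} asked whether, on a smooth $4$--manifold with no smooth
circle action, there is a bound on the primes $p$ for which $\Z_p$ acts smoothly
and effectively.

Our first result concerns Edmonds' question for the homeomorphism type of $K3$.

\begin{thm}\label{t:k3}
Let $n\geq 3$ be odd. There are infinitely many pairwise non-diffeomorphic
symplectic $4$--manifolds $X$, each with an effective symplectic action of
$\zn$, such that
\begin{enumerate}
\item $X$ is homeomorphic to the $K3$ surface;
\item the action is homologically trivial;
\item the action is semi-free, and its fixed set consists of four spheres and
sixteen points.
\end{enumerate}
\end{thm}

\begin{remark}
Locally linear homologically trivial actions on $K3$ exist for all primes
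$p>3$~\cite{edmonds}, and do not exist for $p=2$~\cite{matumoto,ruberman}. Chen
and Kwasik~\cite{chen-kwasik} showed that there are no symplectic ones when the
canonical class is trivial. Theorem~\ref{t:k3} shows that this hypothesis is
needed. Our manifolds are exotic, and we do not settle Edmonds' question for the
standard smooth structure.

It is asserted in~\cite{jhkim} that no homotopy $K3$ surface has a homologically
trivial diffeomorphism of order $3$. The case $n=3$ of Theorem~\ref{t:k3}
contradicts that assertion. Our construction of the actions uses no gauge theory
and is the same for all odd $n$. In Remark~\ref{R:signature} we check its
fixed-point data against the $G$--signature theorem.
\end{remark}

After one stabilization we obtain actions on standard manifolds.

\begin{thm}\label{t:stable}
Let $a,b\geq1$. For every odd $n$, the manifold $\#_a K3\;\#_b(\sts)$, with its
standard smooth structure, has an effective, homologically trivial, smooth action
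of $\zn$. In particular, $K3\,\#\,(\sts)$ has a smooth $\Z_p$ action for every
odd prime $p$, and has no nontrivial smooth circle action.
\end{thm}

Thus the answer to Chen's question is negative, even for simply--connected
manifolds. Chen proved that a bound does exist for holomorphic actions and for
symplectic ones~\cite{chen:orders}. The closest earlier examples that we know are
also his~\cite{chen:orders,chen:hurwitz}. They have symmetries of arbitrarily
large order, and come from equivariant knot surgery on the rational elliptic
surface and on the Kodaira--Thurston manifold. In those examples the smooth
manifold changes with the order, and none is spin with nonzero signature.
Together with known obstructions, our theorems determine which finite groups act
homologically trivially on the manifolds above; see Corollary~\ref{C:groups}.

The idea of branching along a configuration comes from the work of Kim and Ruberman on double point
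surgery~\cite{KR}. They construct $\Z_m\oplus\zn$ actions whose singular set is a
configuration of surfaces, with the two factors fixing different components. They
treat the branched cover one factor at a time, alter it by torus surgeries that
preserve the fundamental group, and recognize the result by means of Montesinos
twins. Our construction has similar features, with $m=2$, but our interest is in the intermediate
quotient by $\Z_2$. The configuration is arranged so that its neighborhood
carries the whole Euler characteristic of the quotient and also kills its
fundamental group. The Lefschetz formula then forces the remaining $\zn$ to act
trivially on homology.
\\[1ex]
{\bf Conventions:}
Manifolds and maps are smooth, and $4$--manifolds are oriented. We regard
$S^1\subset D^2$ as subsets of $\C$, and write $\nu(\cdot)$ for an open tubular
neighborhood. The letter $P$ denotes the sphere with four open disks removed, and
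$t_c$ the Dehn twist along a curve $c\subset P$. Isotopies of $P$ need not fix
its boundary. The integer $n$ is always odd.

\section{Kummer quotients and torus surgery}\label{S:surgery}
Call a diffeomorphism $f\co P\to P$ {\em admissible} if it reverses orientation
and takes each boundary circle to itself. Its mapping torus $N_f$ is a
nonorientable $3$--manifold bounded by four Klein bottles. Let $\wtN_f=N_{f^2}$
be the orientation cover, and let $\iota$ be its covering involution.

After an isotopy, $f$ is complex conjugation on each boundary circle. Each
boundary torus of $\wtN_f$ then has coordinates $(z,w)\in S^1\times S^1$, where
$w$ runs along $\p P$, in which
\begin{equation}\label{E:iota}
\iota(z,w)=(-z,\bar w).
\end{equation}
Fill each of these tori with $D^2\times S^1$. The result is a closed orientable
$3$--manifold $Y_f$, namely the open book with page $P$ and monodromy $f^2$.
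Formula~\eqref{E:iota} extends $\iota$ to an orientation-reversing involution of
$Y_f$. It has eight fixed points, two on each binding circle.

The pair $(Y_f,\iota)$ depends only on the diffeomorphism type of $N_f$. Indeed,
every diffeomorphism of the Klein bottle $(S^1\times S^1)/\iota$ is isotopic to
one induced by $(z,w)\mapsto(z^{\pm1},\pm w)$~\cite{lickorish}, and these maps
extend equivariantly over $D^2\times S^1$.

The involution $\sigma(y,u)=(\iota(y),\bar u)$ of $Y_f\times S^1$ preserves
orientation and has sixteen fixed points. Blow them up to get $\wtX_f$. The lift
of $\sigma$ to $\wtX_f$ fixes exactly the sixteen exceptional spheres.

\begin{definition}
The {\em Kummer quotient} associated to $f$ is the closed $4$--manifold
$X_f=\wtX_f/\sigma$.
\end{definition}

When $(Y_f,\iota)=(T^3,-1)$, this is Kummer's construction of the $K3$ surface.
In general there is a decomposition
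\begin{equation}\label{E:pieces}
X_f=W_f\cup\DD_0\cup\DD_1\cup\DD_2\cup\DD_3.
\end{equation}
Here $W_f=(\wtN_f\times S^1)/\sigma$ is a circle bundle over $N_f$. Each $\DD_i$
is a copy of the minimal resolution $\DD$ of $(D^2\times T^2)/\pm1$, where $T^2$
has coordinates $(w,u)$. Thus $\DD$ is a neighborhood of an elliptic fiber of
type $I_0^*$. It retracts onto a configuration of five spheres of square $-2$,
in which a central sphere $T^2/\pm1$ meets each of four disjoint exceptional
spheres once. In particular $\DD$ is simply--connected and $\chi(\DD)=6$, so
\begin{equation}\label{E:euler}
\chi(X_f)=24.
\end{equation}

Now let $c$ be a simple closed curve in the interior of a fiber $P\subset N_f$.
A neighborhood of $c$ is an orientable solid torus, over which $W_f$ is a
product. The part of $W_f$ over $c$ is therefore a torus $\DT_c=c\times S^1$ with
trivial normal bundle. Let $C=X_f-\nu(\DT_c)$. A basis of $H_1(\p C)$ is given by
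the meridian $\mu$ of $c$, the pushoff $\lambda$ of $c$ in $P$, and the circle
factor $s$. For a primitive class $\alpha\in H_1(\p C)$, let $C(\alpha)$ be the
result of attaching $T^2\times D^2$ to $C$ so that $\p D^2$ goes to $\alpha$.

\begin{proposition}\label{P:twist}
For each integer $k$ we have $X_{t_c^kf}\cong C(\mu\pm k\lambda)$, where the sign
depends only on orientation conventions.
\end{proposition}
\begin{proof}
Composing the monodromy of a surface bundle with $t_c^k$ has the same effect as
Dehn surgery on $c$ with slope $\mu\pm k\lambda$. This changes $N_f$ only inside
$\nu(c)$. It changes $W_f$ by the product of that Dehn surgery with $S^1$, and
leaves the $\DD_i$ alone.
\end{proof}

\section{Fundamental group}\label{S:pi1}
The next result shows that these surgeries never create any fundamental group.

\begin{proposition}\label{P:pi1}
Let $f$ be admissible, and suppose that $c$ does not bound a disk in $P$. Then
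$C=X_f-\nu(\DT_c)$ is simply--connected. Hence every filling $C(\alpha)$, and in
particular $X_f$, is simply--connected.
\end{proposition}
\begin{proof}
Apply van Kampen's theorem to~\eqref{E:pieces}. Since the $\DD_i$ are
simply--connected, $\pi_1(C)$ is the quotient of $\pi_1(W_f-\nu(\DT_c))$ by the
normal closure of the groups $\pi_1(\p\DD_i)$. These contain the fiber of the
circle bundle. So $\pi_1(C)$ is the quotient of $\pi_1(N_f-\nu(c))$ by the normal
closure of the groups of the four boundary Klein bottles.

The curve $c$ divides its fiber into two pieces $P_1$ and $P_2$, each containing
a component of $\p P$. Cutting $N_f-\nu(c)$ along $P_1\cup P_2$ leaves a copy of
$P\times I$. Therefore $\pi_1(N_f-\nu(c))$ is generated by $\pi_1(P)$ and two
loops $x_1,x_2$, where $x_j$ is any loop that crosses $P_j$ once and misses the
other piece.

The group $\pi_1(P)$ is generated by loops freely homotopic into $\p P$, so it
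dies in the quotient. A Klein bottle that meets $P_j$ does so in a single circle
and misses the other piece, because $f$ preserves each component of $\p P$. We
can thus take $x_j$ to be freely homotopic into that Klein bottle, and it dies as
well.

Finally, $\pi_1(C)\to\pi_1(C(\alpha))$ is onto, and $X_f=C(\mu)$.
\end{proof}

\section{Examples}\label{S:examples}
We first show that the $K3$ surface has the form $X_f$. In $T^3=\R^3/\Z^3$,
consider the link $\Gamma$ with components
\[
\gamma_0=\{(t,t,t)\},\quad
\gamma_1=\{(t,0,\tfrac12)\},\quad
\gamma_2=\{(\tfrac12,t,0)\},\quad
\gamma_3=\{(0,\tfrac12,t)\}.
\]
These four circles are disjoint. Each is invariant under $-1$ and contains two
of its eight fixed points. Near $\gamma_i$ the involution $-1$ has the
form~\eqref{E:iota}, where the $z$--circle is a meridian $m_i$ and the
$w$--circle is a linear pushoff $\ell_i$. Write $E=T^3-\nu(\Gamma)$.

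\begin{lemma}\label{L:fibered}
The manifold $E$ fibers over the circle with fiber $P$. The fiber has one
boundary circle on each component of $\p E$, and for $i=1,2,3$ this circle is
$\ell_i$.
\end{lemma}
\begin{proof}
We use three standard facts about the Borromean rings $B\subset S^3$.

First, $0$--surgery on $B$ is $T^3$. The cores of the surgery are three disjoint
circles parallel to the coordinate axes, and the meridians of $B$ become their
linear pushoffs (see~\cite{GS}). Any two such triples of circles are isotopic, so
we may identify $S^3-B$ with $T^3-(\gamma_1\cup\gamma_2\cup\gamma_3)$.

Second, $S^3-B$ is hyperbolic, and its isometry group has order
$48$~\cite{thurston:notes,henry-weeks}. Every isometry preserves the set of
meridian slopes, since on each cusp the meridian is perpendicular to the
null-homologous slope.

Third, $B$ is the closure of the $3$--braid $(\sigma_1\sigma_2^{-1})^3$. The
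braid axis $A$ is the fixed set of a rotation of order $3$ that preserves $B$.

The cyclic permutation of the coordinates of $T^3$ permutes
$\gamma_1,\gamma_2,\gamma_3$. It gives a second $\Z_3$ action on $S^3-B$, with
fixed set $\gamma_0$. By the orbifold theorem~\cite{boileau-porti} and Mostow
rigidity, both actions are conjugate to isometric actions, by diffeomorphisms
homotopic to the identity. By Sylow's theorem, subgroups of order $3$ in a group
of order $48$ are conjugate. So there is a diffeomorphism of $S^3-B$ that takes
$\gamma_0$ to $A$ and preserves the meridian slopes of $B$.

The exterior of $B\cup A$ is fibered by disks spanning $A$, each punctured once
by each component of $B$. This is the required fibration.
\end{proof}

\begin{proposition}\label{P:kummer}
There is an admissible $g\co P\to P$ such that $(Y_g,\iota)$ is equivariantly
diffeomorphic to $(T^3,-1)$, with the binding going to $\Gamma$. In particular,
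$X_g$ is the $K3$ surface.
\end{proposition}
\begin{proof}
The involution $-1$ acts freely on $E$. Let $N$ be the quotient. Since the
equivariant filling in Section~\ref{S:surgery} is unique, it suffices to show
that $N\cong N_g$ for some admissible $g$.

Let $\psi\co\pi_1(E)\to\Z$ be induced by the fibration of Lemma~\ref{L:fibered}.
Then $\psi(\ell_i)=0$ for $i=1,2,3$, and $\psi(m_1)=\pm1$. The group $H_1(E)$ is
generated by the $m_i$ together with $\ell_1,\ell_2,\ell_3$. The involution fixes
each $m_i$ and negates each $\ell_i$, so it preserves $\psi$.

It follows that $\ker\psi=\pi_1(P)$ is normal in $\pi_1(N)$, and that the
quotient is a central extension of $\Z_2$ by $\Z$. Half of the circle $m_1$
projects to a loop in $N$ whose square is $m_1$. Hence the quotient is infinite
cyclic.

Stallings' theorem~\cite{stallings} (see also~\cite[Chapter 11]{hempel}) says
that a compact $P^2$--irreducible $3$--manifold, whose fundamental group maps
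onto $\Z$ with finitely generated free kernel, has a fibration over $S^1$ that
induces this map. The manifold $N$ is $P^2$--irreducible because it is covered
by $E$. Its fibration lifts to a fibration of $E$ in the class $\psi$, so its
fiber is $P$, with one boundary circle on each component of $\p N$. The monodromy
$g$ reverses orientation because $N$ is nonorientable.
\end{proof}

\begin{example}\label{E:cover}
For odd $n$, the power $g^n$ is admissible. Write $Y_n$, $\wtX_n$ and $X_n$ for
the manifolds associated to it. The covering
$\wtN_{g^n}=N_{g^{2n}}\to N_g$ is cyclic of order $2n$. A generator $\tau$ of
its covering group acts on each boundary torus by
\begin{equation}\label{E:tau}
\tau(z,w)=(e^{\pi i/n}z,\bar w),
\end{equation}
and the same formula extends it over $Y_n$. Since $n$ is odd, $\tau^n=\iota$.
The quotient map by $\tau^2$ exhibits $Y_n$ as an $n$--fold cyclic cover of
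$Y_1=T^3$, branched along $\Gamma$.

The map $\widehat\tau(y,u)=(\tau(y),\bar u)$ generates an action of
$\Z_{2n}=\Z_2\oplus\zn$ on $Y_n\times S^1$. The first factor is generated by
$\sigma$, and the second by $\tau^2\times\mathrm{id}$. Near each of the sixteen
fixed points of $\sigma$ there are complex coordinates $(z,v)$, compatible with
the orientation, in which
\begin{equation}\label{E:local}
\sigma(z,v)=(-z,-v),\qquad (\tau^2\times\mathrm{id})(z,v)=(\zeta z,v),
\end{equation}
where $\zeta$ is a primitive $n$th root of unity. Blowing up in these
coordinates lifts the action to $\wtX_n$. Its singular set is a configuration of
sixteen spheres, fixed by $\Z_2$, and four tori, fixed by $\zn$. At the double
points the action has standard type in the sense of~\cite{KR}. Dividing by the
first factor leaves an action of $\zn$ on $X_n$.
\end{example}

\subsection{An invariant symplectic form}
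We use an equivariant version of Thurston's
construction~\cite{thurston:symplectic}.

\begin{proposition}\label{P:symplectic}
The manifold $X_n$ has a $\zn$--invariant symplectic form. For $n\geq3$ its
canonical class is nonzero, and $X_n$ is not diffeomorphic to the $K3$ surface.
\end{proposition}
\begin{proof}
Let $h\co Y_n\to\R/\Z$ be the branched covering $Y_n\to T^3$ followed by the sum
of the three coordinates. The level tori of that sum are transverse to $\Gamma$
and meet it in $3+1+1+1=6$ points. So $h$ is a fibration, and its fiber $\Sigma$
is connected with $\chi(\Sigma)=-6(n-1)$.

Choose a closed $2$--form $\Omega$ on $Y_n$ with $\Omega\wedge dh>0$. The map
$\tau$ covers $-1$, so it reverses both $dh$ and the orientation of $Y_n$. Hence
$\tau^*\Omega\wedge dh>0$, and after averaging we may assume
$\tau^*\Omega=\Omega$. Writing $u=e^{i\vartheta}$, the form
\[
\omega=\Omega+dh\wedge d\vartheta
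\]
on $Y_n\times S^1$ is symplectic and invariant under $\widehat\tau$.

By the equivariant Darboux theorem, the coordinates in~\eqref{E:local} may be
chosen so that $\omega$ is standard. Resolve each singular point of
$(Y_n\times S^1)/\sigma$ by removing a small round ball from $\C^2/\pm1$ and
collapsing the Hopf circles on its boundary. This symplectic cut~\cite{lerman}
commutes with $U(2)$, so it produces an invariant symplectic form on $X_n$.

For $u\neq\pm1$, and for sufficiently small balls, $\Sigma\times\{u\}$ embeds in
$X_n$ as a symplectic surface of square zero. By the adjunction formula, the
canonical class takes the value $6(n-1)$ on it. We have $b_2^+(X_n)=3$ by
Theorem~\ref{T:stable} below, whose proof does not use this proposition. Hence
the canonical class is a Seiberg--Witten basic class~\cite{taubes}. The only
basic class of the $K3$ surface is $0$.
\end{proof}

\section{Stable classification}\label{S:stable}
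Wall's theorem gives no uniform bound on the number of copies of $\sts$ needed to
make the members of an infinite family diffeomorphic. In this section we show
that one copy suffices for all of the $X_n$.

\begin{theorem}\label{T:stable}
For every odd $n$, the manifold $X_n$ is spin, and there is an
orientation-preserving diffeomorphism
$X_n\,\#\,(\sts)\cong K3\,\#\,(\sts)$. In particular, $X_n$ is homeomorphic to
the $K3$ surface.
\end{theorem}

The first step is a spin version of the round handle argument of Baykur and
Sunukjian~\cite{BS}. We phrase it in terms of Montesinos twins~\cite{montesinos}.

\begin{lemma}\label{L:twin}
Let $C$ be a compact simply--connected spin $4$--manifold with $\p C=T^3$, and
let $\alpha,\beta$ be two members of a basis of $H_1(\p C)$. If the spin
structure extends over both $C(\alpha)$ and $C(\beta)$, then
$C(\alpha)\,\#\,(\sts)\cong C(\beta)\,\#\,(\sts)$.
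\end{lemma}
\begin{proof}
Write $\p C=S^1_\alpha\times S^1_\beta\times S^1$, and view a collar of $\p C$ as
a torus bundle over the annulus $S^1\times[0,1]$, with $\p C$ lying over
$S^1\times\{1\}$. Collapsing every $\alpha$--circle in $\p C$ to a point gives
$C(\alpha)$, and similarly for $\beta$.

Divide $S^1\times\{1\}$ into two arcs $I_\alpha$ and $I_\beta$. Let $Z$ be the
closed manifold obtained by collapsing the $\alpha$--circles over $I_\alpha$ and
the $\beta$--circles over $I_\beta$. Over the two common endpoints the local
model is the standard torus action on $\C^2$. The two arcs become spheres
meeting in two points, so $Z$ is the union of $C$ with a neighborhood of a twin.

Over a half-disk neighborhood of $I_\beta$, the manifold $C(\alpha)$ is
$S^1_\beta\times B^3$ and $Z$ is $D^2\times S^2$. Elsewhere they agree. Thus $Z$
is obtained from $C(\alpha)$ by surgery on a circle parallel to $\beta$, with its
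translation-invariant framing. The spin structure extends over this surgery
exactly when it extends over a $2$--handle attached to that framed circle. It
does so because it extends over $C(\beta)$. Hence $Z$ is spin.

Surgery on a circle in the simply--connected manifold $C(\alpha)$ is connected
sum with one of the two $S^2$--bundles over $S^2$. Since $Z$ is spin,
$Z\cong C(\alpha)\,\#\,(\sts)$. The same argument applies with $\alpha$ and
$\beta$ interchanged.
\end{proof}

\begin{lemma}\label{L:square}
Let $f$ be admissible, and let $f'=t_c^{\pm2}f$, where $c$ does not bound a disk
in $P$. If $X_f$ is spin, then so is $X_{f'}$, and
$X_{f'}\,\#\,(\sts)\cong X_f\,\#\,(\sts)$.
\end{lemma}
\begin{proof}
By Proposition~\ref{P:pi1}, $C=X_f-\nu(\DT_c)$ is simply--connected. By
Proposition~\ref{P:twist}, $X_f=C(\mu)$ and $X_{f'}=C(\mu')$, where
$\mu'=\mu\pm2\lambda$.

The spin structure of $C$, restricted to $\p C=T^3$, differs from the
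translation-invariant one by a homomorphism $\epsilon\co H_1(\p C)\to\Z_2$. It
extends over $C(\alpha)$ if and only if $\epsilon(\alpha)=1$. By hypothesis
$\epsilon(\mu)=1$. So $\epsilon(\mu')=1$, and $X_{f'}$ is spin.

One of the two classes $s$ and $s+\mu$ also has $\epsilon=1$. Call it $\beta$.
The classes $\mu,\lambda$ form a basis of $H_1(\p C)/\langle\beta\rangle$, in
which both $\mu$ and $\mu'$ are primitive. Hence each of the pairs
$\{\mu,\beta\}$ and $\{\mu',\beta\}$ is part of a basis of $H_1(\p C)$. Two
applications of Lemma~\ref{L:twin} give
\[
C(\mu)\,\#\,(\sts)\cong C(\beta)\,\#\,(\sts)\cong C(\mu')\,\#\,(\sts).\qedhere
\]
\end{proof}

\begin{lemma}\label{L:braid}
If $f$ is admissible, then $f^2$ is isotopic to a product of maps $t_c^{\pm2}$,
where each $c$ has two components of $\p P$ on either side.
\end{lemma}
\begin{proof}
Let $G$ be the group of isotopy classes of orientation-preserving
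diffeomorphisms of $P$ that take each boundary circle to itself. This is the pure
mapping class group of the four-punctured sphere, and
\[
G=\langle t_1,t_2,t_3\mid t_1t_2t_3=1\rangle.
\]
Here the $t_j$ are the twists along the three interior curves of a lantern, one
for each way of dividing the boundary circles into two pairs~\cite{FM}. Twists
along curves that give the same division are conjugate in $G$. Let $H$ be the
normal closure of $t_1^2,t_2^2,t_3^2$. Then $G/H\cong\Z_2\oplus\Z_2$, and we must
show that $f^2\in H$.

Let $r$ be the reflection of $P$ in a circle passing through all four holes, and
write $f=kr$ with $k\in G$. Conjugation by $r$ takes $t_j$ to the inverse of a
twist along a curve that gives the same division. It therefore acts trivially on
$G/H$. Since $r^2=1$, the element $f^2=k\cdot rkr^{-1}$ has the same image in
$G/H$ as $k^2$, which is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:stable}]
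Write $g^n=(g^2)^{(n-1)/2}g$. By Lemma~\ref{L:braid}, we can pass from $g$ to
$g^n$ by composing with maps $t_c^{\pm2}$, one at a time. By
Proposition~\ref{P:kummer}, $X_g$ is the $K3$ surface, which is spin. Applying
Lemma~\ref{L:square} at each step shows that $X_n$ is spin and gives the stated
diffeomorphism. So $X_n$ is a smooth simply--connected manifold whose
intersection form is even, of rank $22$ and signature $-16$. By Freedman's
theorem~\cite{freedman}, it is homeomorphic to $K3$.
\end{proof}

\section{Group actions}\label{S:actions}
It remains to determine how the group in Example~\ref{E:cover} acts on homology.

\begin{proposition}\label{P:trivial}
Let $n\geq3$. Every nontrivial element of $\zn$ has the same fixed set in $X_n$,
consisting of four spheres and sixteen points. The action is homologically
trivial.
\end{proposition}
\begin{proof}
The group $\Z_{2n}$ acts freely on $\wtN_{g^n}\times S^1$, so $\zn$ acts freely
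on $W_{g^n}$. On $(D^2\times T^2)/\pm1$, a nontrivial element $\rho\in\zn$
multiplies the coordinate $z\in D^2$ by an $n$th root of unity $\xi\neq1$. Since
$n$ is odd, $\xi\neq-1$, and so the fixed set there is $\{z=0\}$.

In the coordinates~\eqref{E:local}, a neighborhood of each exceptional sphere in
$\DD$ is covered by two charts, $(v^2,z/v)$ and $(z^2,v/z)$. After replacing
$\xi$ by $\bar\xi$ if necessary, $\rho$ acts on them with weights $(1,\xi)$ and
$(\xi^2,\xi^{-1})$. So the fixed set of $\rho$ in $\DD$ consists of the central
sphere and one isolated point on each of the four exceptional spheres.

The fixed set in $X_n$ therefore has Euler characteristic $4\cdot2+16=24$. The
Lefschetz number of a periodic diffeomorphism is the Euler characteristic of its
fixed set. Since $X_n$ is simply--connected, this gives
\[
2+\operatorname{tr}\bigl(\rho_*|H_2(X_n)\bigr)=24.
\]
By~\eqref{E:euler}, $H_2(X_n)\cong\Z^{22}$. An automorphism of $\Z^{22}$ that has
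finite order and trace $22$ is the identity.
\end{proof}

\begin{remark}\label{R:signature}
The $G$--signature theorem~\cite{AS} provides an independent check. Write
$\xi=e^{i\theta}$. In each $\DD_i$, the central sphere contributes
$-2\csc^2(\theta/2)$. Each of the four isolated points contributes
\[
\cot(\theta)\cot(\theta/2)=\tfrac12\bigl(\cot^2(\theta/2)-1\bigr).
\]
The total for $\DD_i$ is $-4$, whatever the value of $\theta$. The total for
$X_n$ is thus $-16$, the signature of $X_n$, as it must be for a homologically
trivial action.
\end{remark}

\subsection{Infinitely many homotopy $K3$ surfaces}
We recall the knot surgery theorem of Fintushel and Stern~\cite{FS}. Let $X$ be
simply--connected with $b_2^+>1$. Let $\DT\subset X$ be a homologically essential
torus that is a regular fiber in a cusp neighborhood and has simply--connected
complement. Then the manifold $X_K$ obtained by knot surgery along $\DT$ is
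homeomorphic to $X$, and
\[
\ssw_{X_K}=\ssw_X\cdot\Delta_K\bigl(\exp(2[\DT])\bigr).
\]
If $X$ and $\DT$ are symplectic and $K$ is fibered, then the surgery can be done
symplectically.

\begin{proof}[Proof of Theorem~\ref{t:k3}]
By Propositions~\ref{P:symplectic} and~\ref{P:trivial} and
Theorem~\ref{T:stable}, the manifold $X_n$ has properties (i)--(iii). To obtain
infinitely many examples we perform knot surgery on a free orbit of tori, as
in~\cite{chen:orders}.

Let $\DT$ be the image of $\{z_0\}\times T^2$ in $\DD_0$. This torus is
symplectic, and hence homologically essential, provided that $z_0\neq0$ is small
and the balls in the proof of Proposition~\ref{P:symplectic} are smaller still.
It is a regular fiber of the elliptic fibration on $\DD_0$. Since a fiber of type
$I_0^*$ deforms to a collection of singular fibers that includes a cusp, $\DT$
lies in a cusp neighborhood. It is also isotopic to $\DT_c$ for a curve $c$
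parallel to a component of $\p P$. Its complement is therefore simply--connected,
by Proposition~\ref{P:pi1}.

The orbit of $\DT$ consists of $n$ disjoint regular fibers. Perform symplectic
knot surgery along $\DT$ using the torus knot $K=T(2,2k+1)$, and use the action
to transport this surgery to the other fibers of the orbit. The resulting
manifold $X_{n,k}$ has a semi-free symplectic $\zn$ action with the same fixed
set as before.

Knot surgeries on parallel fibers combine into a single knot surgery. Here the
combined knot is a connected sum of $n$ knots, each of which is $K$ or its mirror
image. Hence $X_{n,k}$ is homeomorphic to $K3$, and
\[
\ssw_{X_{n,k}}=\ssw_{X_n}\cdot\Delta_K\bigl(\exp(2[\DT])\bigr)^n.
\]
The Lefschetz argument of Proposition~\ref{P:trivial} shows that the action on
$X_{n,k}$ is homologically trivial.

By~\cite{taubes}, $\ssw_{X_n}\neq0$. So $X_{n,k}$ has two basic classes that
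differ by $d[\DT]$ for some $d\geq4nk$. Any one manifold has only finitely many
basic classes, which bounds the divisibility of their nonzero differences. Thus
the $X_{n,k}$ fall into infinitely many diffeomorphism types.
\end{proof}

\subsection{Actions on standard manifolds}
\begin{proof}[Proof of Theorem~\ref{t:stable}]
We may assume $n\geq3$. At a point on a fixed sphere of $X_n$, the tangent
representation is $\C_\zeta\oplus\C$, where a generator acts by a primitive $n$th
root of unity $\zeta$ on the first summand and trivially on the second. Let $\zn$
act on $\sts$ by rotating the first factor by $\zeta$. This action is
homologically trivial, and has a fixed sphere with the same tangent
representation.

That representation has an orientation-reversing automorphism, given by
conjugation in the second summand. We can therefore form equivariant connected
sums at points of the fixed spheres. This gives an effective, homologically
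trivial action on $\#_aX_n\;\#_b(\sts)$. Since $b\geq1$, Theorem~\ref{T:stable}
allows us to replace the copies of $X_n$ by $K3$, one at a time. So this manifold
is diffeomorphic to $\#_aK3\;\#_b(\sts)$.

Finally, the manifold is spin and has signature $-16a\neq0$. By~\cite{AH}, it has
no nontrivial smooth circle action.
\end{proof}

\begin{corollary}\label{C:groups}
Let $a,b\geq1$. For a finite group $G$, the following are equivalent.
\begin{enumerate}
\item $G$ is cyclic of odd order.
\item $G$ acts smoothly, effectively and homologically trivially on some manifold
homeomorphic to $K3$.
\item $G$ acts smoothly, effectively and homologically trivially on
$\#_aK3\;\#_b(\sts)$.
\end{enumerate}
\end{corollary}
\begin{proof}
Theorems~\ref{t:k3} and~\ref{t:stable} show that (i) implies (ii) and (iii).

Conversely, suppose that $G$ acts in this way on a closed simply--connected spin
$4$--manifold $X$ with nonzero signature. Since $b_2(X)\geq3$, the group $G$ is
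abelian of rank at most two~\cite{mccooey:symmetry}. If it had rank two, then $X$
would be homeomorphic to a connected sum of copies of $\pm\mathbb{CP}^2$ and
$\sts$~\cite{mccooey:zpzp}, which it is not. So $G$ is cyclic. A simply--connected
spin $4$--manifold with a homologically trivial involution has signature
zero~\cite{ruberman}, so the order of $G$ is odd.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AH}
M.~F. Atiyah and F.~Hirzebruch, \emph{Spin-manifolds and group actions}, Essays
on Topology and Related Topics, Springer, 1970, 18--28.

\bibitem{AS}
M.~F. Atiyah and I.~M. Singer, \emph{The index of elliptic operators.~III}, Ann.
of Math. \textbf{87} (1968), 546--604.

\bibitem{BS}
R.~\.I. Baykur and N.~Sunukjian, \emph{Round handles, logarithmic transforms and
smooth $4$--manifolds}, J. Topol. \textbf{6} (2013), 49--63.

\bibitem{boileau-porti}
M.~Boileau and J.~Porti, \emph{Geometrization of $3$--orbifolds of cyclic type},
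Ast\'erisque \textbf{272} (2001).

\bibitem{chen:orders}
W.~Chen, \emph{On the orders of periodic diffeomorphisms of $4$--manifolds}, Duke
Math. J. \textbf{156} (2011), 273--310.

\bibitem{chen:hurwitz}
W.~Chen, \emph{Hurwitz-type bound, knot surgery, and smooth
$S^1$--four-manifolds}, Math. Z. \textbf{276} (2014), 267--279.

\bibitem{chen-kwasik}
W.~Chen and S.~Kwasik, \emph{Symplectic symmetries of $4$--manifolds}, Topology
\textbf{46} (2007), 103--128.

\bibitem{edmonds}
A.~L. Edmonds, \emph{Construction of group actions on four-manifolds}, Trans.
Amer. Math. Soc. \textbf{299} (1987), 155--170.

\bibitem{FM}
B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton
University Press, 2012.

\bibitem{FS}
R.~Fintushel and R.~J. Stern, \emph{Knots, links, and $4$--manifolds}, Invent.
Math. \textbf{134} (1998), 363--400.

\bibitem{freedman}
M.~H. Freedman, \emph{The topology of four-dimensional manifolds}, J.
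Differential Geom. \textbf{17} (1982), 357--453.

\bibitem{GS}
R.~E. Gompf and A.~I. Stipsicz, \emph{$4$--manifolds and Kirby calculus}, Grad.
Stud. Math. 20, Amer. Math. Soc., 1999.

\bibitem{hempel}
J.~Hempel, \emph{$3$--manifolds}, Ann. of Math. Stud. 86, Princeton University
Press, 1976.

\bibitem{henry-weeks}
S.~R. Henry and J.~R. Weeks, \emph{Symmetry groups of hyperbolic knots and
links}, J. Knot Theory Ramifications \textbf{1} (1992), 185--201.

\bibitem{KR}
H.~J. Kim and D.~Ruberman, \emph{Double point surgery and configurations of
surfaces}, J. Topol. \textbf{4} (2011), 573--590.

\bibitem{jhkim}
J.~H. Kim, \emph{Rigidity of periodic diffeomorphisms of homotopy $K3$ surfaces},
Q. J. Math. \textbf{59} (2008), 237--256.

\bibitem{kirby}
R.~Kirby (ed.), \emph{Problems in low-dimensional topology}, Geometric Topology
(Athens, GA, 1993), Amer. Math. Soc., 1997, 35--473.

\bibitem{lerman}
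E.~Lerman, \emph{Symplectic cuts}, Math. Res. Lett. \textbf{2} (1995), 247--258.

\bibitem{lickorish}
W.~B.~R. Lickorish, \emph{Homeomorphisms of non-orientable two-manifolds}, Proc.
Cambridge Philos. Soc. \textbf{59} (1963), 307--317.

\bibitem{matumoto}
T.~Matumoto, \emph{Homologically trivial smooth involutions on $K3$ surfaces},
Aspects of Low Dimensional Manifolds, Adv. Stud. Pure Math. 20, 1992, 365--376.

\bibitem{mccooey:symmetry}
M.~P. McCooey, \emph{Symmetry groups of four-manifolds}, Topology \textbf{41}
(2002), 835--851.

\bibitem{mccooey:zpzp}
M.~P. McCooey, \emph{Four-manifolds which admit $\Z_p\times\Z_p$ actions}, Forum
Math. \textbf{14} (2002), 495--507.

\bibitem{montesinos}
J.~M. Montesinos, \emph{On twins in the four-sphere.~I}, Quart. J. Math. Oxford
\textbf{34} (1983), 171--199.

\bibitem{ruberman}
D.~Ruberman, \emph{Involutions on spin $4$--manifolds}, Proc. Amer. Math. Soc.
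\textbf{123} (1995), 593--596.

\bibitem{stallings}
J.~Stallings, \emph{On fibering certain $3$--manifolds}, Topology of
$3$--manifolds and Related Topics, Prentice-Hall, 1962, 95--100.

\bibitem{taubes}
C.~H. Taubes, \emph{The Seiberg--Witten invariants and symplectic forms}, Math.
Res. Lett. \textbf{1} (1994), 809--822.

\bibitem{thurston:symplectic}
W.~P. Thurston, \emph{Some simple examples of symplectic manifolds}, Proc. Amer.
Math. Soc. \textbf{55} (1976), 467--468.

\bibitem{thurston:notes}
W.~P. Thurston, \emph{The geometry and topology of three-manifolds}, Princeton
lecture notes, 1979.

\end{thebibliography}

\end{document}
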